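\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ass}{Assumption}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\BDiff}{BDiff}
\DeclareMathOperator{\Emb}{Emb}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Diffeomorphisms of four-manifolds with cyclic covers]
{Diffeomorphisms of four-manifolds with a homologically finite cyclic cover:
The master equation and homotopy groups of infinite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

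\begin{abstract}
Let $X$ be a compact oriented smooth $4$-manifold with a connected infinite
cyclic cover whose Betti numbers are finite. We prove that every homotopy group
of the diffeomorphism group of $X$ contains a free abelian group of infinite
rank. This applies to $S^1\times S^3$, to all oriented mapping tori and to all
$2$-knot exteriors. It follows that, on every component of the space of
$2$-knots in $S^4$, all higher homotopy groups have infinite rank.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The mapping class groups of $S^1\times D^3$ and $S^1\times S^3$ are not
finitely generated. This was proved by Budney and Gabai \cite{BG} and, for
$S^1\times D^3$ and some closed products, by Watanabe \cite{W3}. It has since
been extended to hyperbolic manifolds \cite{BG2} and to certain manifolds with
$1$-handles \cite{LXZ}. Much less is known about the higher homotopy groups of
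diffeomorphism groups in dimension four. Kontsevich's characteristic classes
\cite{K} give nontrivial elements for $D^4$ \cite{W1,W2}, but only finitely
many independent ones in each degree. Gauge theory gives groups of infinite
rank in a finite range of degrees, on simply connected manifolds chosen
according to the range \cite{AR}. To our knowledge it has remained open,
already for $S^1\times S^3$, whether the infinite generation found in
\cite{BG,W3} persists in all degrees.

We show that it does. \emph{If a compact oriented smooth $4$-manifold $X$ has a
connected infinite cyclic cover with finite Betti numbers, then
$\pi_j\Diff_\partial(X)$ contains a free abelian group of infinite rank for
every $j\ge0$.} No assumption is made on the universal cover of $X$.

Notation is fixed in Section~\ref{sec-prel}, and propagators are constructed in
Section~\ref{sec-prop}. In Section~\ref{sec-action} we assemble configuration
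space integrals into an action, prove a master equation for it, and deduce an
obstruction to the triviality of a bundle. Section~\ref{sec-fam} describes the
families of diffeomorphisms. The obstruction is evaluated on them in
Section~\ref{sec-eval}, which ends with the main Theorem~\ref{thm-main} for
closed manifolds. Manifolds with boundary and spaces of $2$-knots are treated
in Section~\ref{sec-gen}, and signs in Appendix~\ref{app-sign}.

Several ingredients are known. The families are instances of Watanabe's graph
surgery \cite{W1,W2}, and the evaluation by means of a propagator depending
locally on the surgery parameters follows Kuperberg and Thurston \cite{KT}.
Propagators for acyclic local systems go back to \cite{AS,BC} and, in arbitrary
dimension, to \cite{CR}. Their versions for infinite cyclic covers are due to
March\'e and Lescop \cite{L}, and were used for the theta graph in \cite{W3}.
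Our sum over planar graphs is a relative of the $\mathfrak{gl}(N)$ weight
system \cite{BN}. We prove everything that we use about these objects.

The difficulty lies with the separating edges of a graph. Such an edge carries
the trivial local system, which is never acyclic, so it has no closed
propagator. We replace whatever lies beyond a separating edge by an auxiliary
form $\gamma$, subject to an equation of motion. (A different treatment of
nonacyclic systems, also through a master equation, is given in \cite{CM}.)
The equation of motion is obstructed by the homology of the cover. We remove
the obstruction with a finite difference operator built from a polynomial that
annihilates this homology. Since every cycle of our graphs has nonzero winding
number, there are no hidden faces and no framing is needed.

\section{Preliminaries}\label{sec-prel}
Manifolds and bundles are smooth, and (co)homology has real coefficients unless
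others are indicated. We write $\Diff_\partial$ for the group of
diffeomorphisms that are the identity near the boundary, and we put
$K=S^1\times D^3$. The following assumptions hold until Section~\ref{sec-gen}.

\begin{Ass}\label{ass1}
$M$ is a closed connected oriented $4$-manifold.
\end{Ass}

\begin{Ass}\label{ass2}
There is a primitive class $\xi\in H^1(M;\bbZ)$ whose infinite cyclic cover
$\tilde M$ has finite Betti numbers.
\end{Ass}

Assumption~\ref{ass2} says that $H_*(\tilde M)$ is a torsion module over
$\bbR[t^{\pm1}]$, where $t$ acts by the deck transformation $\tau$.
Equivalently, the local system defined by $\xi$ is acyclic over any field
containing $\bbR(t)$. It holds whenever $M$ fibers over the circle.

By an \emph{$M$-bundle} we mean a bundle $E\to B$ over a compact manifold, with
fiber $M$, whose structure group preserves $\xi$ and the orientation. Such a
diffeomorphism acts on the quotient $\tilde M^q/\tau$ by the diagonal action,
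independently of the choice of a lift. We denote the associated bundle by
$E^{[q]}$; thus $E^{[1]}=E$.

Locally over $B$, choose a function $f$ on the cover with $f(\tau x)=f(x)+1$.
Patching the functions $f(y)-f(x)$ with a partition of unity on $B$, we get a
proper function $\delta$ on $E^{[2]}$ satisfying
\begin{equation}\label{eq-delta}
\delta(x,y)+\delta(y,z)=\delta(x,z),\qquad \delta(x,\tau x)=1 .
\end{equation}

Our convention for push-forwards is
$\pi_*(\omega\wedge\pi^*\omega')=\pi_*\omega\wedge\omega'$. For
even-dimensional fibers, Stokes' theorem then reads
$\dd\pi_*=\pi_*\dd-\pi_{\partial*}$.

\section{Propagators}\label{sec-prop}
Let $C_2(E)$ be the real blow-up of $E^{[2]}$ along the diagonal $\{x=y\}\cong
E$. The new boundary face is an $S^3$-bundle over $E$, whose fibers we orient
as unit spheres. We call a form on $E^{[2]}$ or on $C_2(E)$ \emph{one-sided} if
$\delta$ is bounded below on its support.

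\begin{Def}
A \emph{propagator} is a closed one-sided $3$-form on $C_2(E)$ with integral
$1$ over the boundary spheres.
\end{Def}

\begin{Lem}\label{lem-prop}
Let $N\subset E$ be a compact submanifold of codimension zero. Integration over
the boundary spheres identifies the cohomology of the one-sided forms on
$\{x\in N\}\subset C_2(E)$ with $H^{*-3}(N)$. In particular, propagators exist,
and any two are the ends of a propagator for $E\times[0,1]\to B\times[0,1]$.
\end{Lem}

\begin{proof}
The part $\{x\in N\}$ of $E^{[2]}$ is an infinite cyclic cover of
$N\times_BE$. Its one-sided forms compute the cohomology of $N\times_BE$ with
local coefficients in the field $\bbR((t))$. This cohomology vanishes, because
the fibers of $N\times_BE\to N$ are acyclic by Assumption~\ref{ass2}. The first
claim follows from the Gysin sequence of the diagonal. Taking $N=E$, we see
that propagators exist and that two of them satisfy $\eta'-\eta=\dd\kappa$ with
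$\kappa$ one-sided. They are joined by $\eta+\dd(u\kappa)$, $u\in[0,1]$.
\end{proof}

For a single fiber we need a propagator with a bounded denominator. Write
$\tau^*$ for the pull-back by $(x,y)\mapsto(x,\tau y)$.

\begin{Lem}\label{lem-std}
There are a propagator $\eta^0$ on $C_2(M)$, a nonconstant polynomial $Q$ with
$Q(0)\ne0$, and a number $R$, such that $Q(\tau^*)\eta^0$ vanishes where
$|\delta|>R$.
\end{Lem}

\begin{proof}
As in \cite{BC,CR}, we cut off a global angular form near the diagonal. This
gives a compactly supported form $\theta$ on $C_2(M)$, with integral $1$ over
the spheres, such that $\dd\theta$ is smooth on $M^{[2]}$. The group
$H^4_c(M^{[2]})=H^4(M\times M;\bbR[t^{\pm1}])$ is a torsion module. Hence
$Q(\tau^*)\dd\theta=\dd\zeta$ for some $Q$ as in the statement and some
compactly supported form $\zeta$ on $M^{[2]}$. The one-sided forms on $M^{[2]}$
are a vector space over $\bbR((t))$, so $Q(\tau^*)$ is invertible on them. We
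take $\eta^0=\theta-Q(\tau^*)^{-1}\zeta$.
\end{proof}

The data $\eta^0$, $Q$, $R$ depend only on $(M,\xi)$ and are now fixed.

\section{The action}\label{sec-action}
We fix $k\ge1$ and put $n=k+2$.

\subsection{Planar graphs and blocks}
By a \emph{planar graph} we mean a connected trivalent ribbon graph of genus
zero whose faces are numbered $1,\dots,n$. Loops and multiple edges are
allowed. Such a graph has $2k$ vertices, $3k$ edges and no nontrivial
automorphisms. For $m\in\bbZ^n$ with $\sum m_a=0$, let $\beta_m$ be the
integral cohomology class with value $m_a$ on the boundary of the face $a$. On
a simple cycle, $\beta_m$ is up to sign a sum $\sum_{a\in S}m_a$ with
$\emptyset\ne S\subsetneq\{1,\dots,n\}$. We call these the \emph{partial sums}
of $m$, and we only consider vectors $m$ whose partial sums are all nonzero.

An edge is a bridge if and only if it has the same face $j$ on both sides.
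Removing a bridge leaves two \emph{branches}, each rooted at an end of the
bridge. The \emph{type} of a branch is $\sigma=(S,j)$, where $S$ is the set of
its faces other than $j$. The opposite branch has type $\sigma^*=(S^*,j)$,
where $S^*$ is the complement of $S\cup\{j\}$. We put $|\sigma|=|S|$, so that
$1\le|\sigma|\le k$ and $|\sigma|+|\sigma^*|=k+1$. A branch of type $\sigma$
has $2|\sigma|-1$ vertices and $3|\sigma|-2$ edges.

In Appendix~\ref{app-sign} we define a sign $\eps$ for planar graphs and for
branches with ordered edges. It is alternating in the order of the edges and
has the following properties.
\begin{itemize}
\item[(S1)] Contracting an edge and expanding the resulting $4$-valent vertex
in the other planar way (a \emph{flip}) changes $\eps$.
\item[(S2)] Reversing the cyclic order at a vertex where three bridges meet
changes $\eps$.
\item[(S3)] If the edges of $G$ are listed as a bridge, then its branch $t$ of
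type $\sigma$, then the opposite branch $t'$, then
$\eps(G)=c_\sigma\,\eps(t)\,\eps(t')$, where $c_\sigma=\pm1$ depends only on
$\sigma$.
\end{itemize}
Exchanging $t$ and $t'$ gives $c_{\sigma^*}=(-1)^{|\sigma||\sigma^*|}c_\sigma$.
For each type we fix a model branch $t_\sigma$ with ordered edges, and we
normalize the signs of branches so that $\eps(t_\sigma)=1$.

Delete all the bridges of a planar graph. A component that is not a single
vertex is called a \emph{block}. A block retains the numbers of its faces and
the stubs of the deleted bridges, which we call \emph{legs}. Each leg is
labeled by the type of the branch lying beyond it. Attaching the model branches
to the legs of a block $H$ gives a planar graph $G(H)$, and $\beta_m$ restricts
from $G(H)$ to $H$.

Every edge of a block separates two faces $a<b$. We direct it so that $a$ is on
its left. The weights $b-a$ form a positive circulation, so \emph{every edge of
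a block lies on a directed cycle}.

\subsection{Configuration space integrals}
Let $H$ be a block with $q$ vertices. Represent $\beta_m$ by an integral
cocycle $(n_e)$. For an edge $e$ from $u$ to $v$, define
\[
p_e\colon E^{[q]}\to E^{[2]},\qquad p_e(x)=(x_u,\tau^{n_e}x_v).
\]
Since $\beta_m$ is nonzero on all simple cycles, the edges $e$ for which
$p_e(x)$ lies on the diagonal form a forest, for every $x$. So the preimages of
the diagonal are in general position. Blowing up all of them, we get a manifold
with corners $C_H$ and maps $p_e\colon C_H\to C_2(E)$. The fiberwise boundary
of $C_H$ has one face for each edge $e$ that is not a loop, and this face is an
$S^3$-bundle over $C_{H/e}$. A different cocycle gives a canonically isomorphic
space.

Given a propagator $\eta$, put $\eta_e=p_e^*\eta$. The product of all the
$\eta_e$ has compact support. Indeed, on its support all the functions
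$\delta\circ p_e$ are bounded below. By \eqref{eq-delta} their sum along a
directed cycle is constant, so they are bounded above too.

A \emph{potential} is a collection $\gamma$ of forms
$\gamma_\sigma(m)\in\Omega^{|\sigma|+1}(E)$, one for each type $\sigma=(S,j)$,
depending on $m$ only through $(m_a)_{a\in S}\in\bbZ^S$. We define
\[
\calS=\sum_H\eps(G(H))\int_{C_H/B}\ \prod_{\text{edges }e}\eta_e
\prod_{\text{legs }\sigma}\gamma_\sigma\ \in\Omega^k(B).
\]
Here $\int_{C_H/B}$ is the push-forward, and $\gamma_\sigma$ is placed at the
vertex carrying the leg. The sign refers to the order of the factors, where
$\gamma_\sigma$ stands for the bridge followed by the edges of $t_\sigma$. The
parities agree, so the order is immaterial.

If $H$ has a leg $\sigma^*$, let $t(H)$ be the branch of type $\sigma$ obtained
by attaching the models to its other legs. The position of the root gives a
bundle $C_H\to E$, and we define
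\[
A_\sigma=\sum_{H\text{ with a leg }\sigma^*}\eps(t(H))\int_{C_H/E}\
\prod_{\text{edges }e}\eta_e\prod_{\text{legs }\sigma_1\ne\sigma^*}
\gamma_{\sigma_1}\ \in\Omega^{|\sigma|+2}(E).
\]
This form depends only on $(m_a)_{a\in S}$. The types $\sigma_1=(S_1,j_1)$ that
occur in it satisfy $S_1\subsetneq S$ and $j_1\in S\cup\{j\}$.

Finally we put
$\langle u,v\rangle=\sum_\sigma c_\sigma\int_{E/B}u_\sigma\wedge v_{\sigma^*}$.
This pairing is symmetric on collections with the same degrees as $A$. The
\emph{curvature} and the \emph{action} are
\[
F_\sigma=\dd\gamma_\sigma-A_\sigma,\qquad
I=\calS-\tfrac12\langle\gamma,\dd\gamma\rangle .
\]

\subsection{The master equation}
For a collection $u$ with the same degrees as $A$, let $A_\sigma'[u]$ and
$\calS'[u]$ be obtained by applying to the integrands the odd derivation
$\gamma_{\sigma_1}\mapsto u_{\sigma_1}$. By (S3) we have
$\calS'[u]=\langle u,A\rangle$.

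\begin{Thm}\label{thm-ME}
For every propagator and every potential,
\[
\dd A_\sigma=A'_\sigma[F],\qquad \dd I=-\tfrac12\langle F,F\rangle .
\]
\end{Thm}

\begin{proof}
We apply Stokes' theorem. The interior terms are $A'_\sigma[\dd\gamma]$ and
$\calS'[\dd\gamma]$. On the face belonging to an edge $e$, every factor other
than $\eta_e$ is pulled back from $C_{H/e}$. So the contribution of $(H,e)$ is
found by moving $\eta_e$ to the front, deleting it, and integrating over
$C_{H/e}$. No other sign occurs, since $M$ has even dimension and the antipodal
map of $S^3$ preserves the orientation.

Now flip $e$. This does not affect $\beta_m$ or the directions of the other
edges, and no other edge becomes a bridge. There are three cases.

\emph{The new edge is not a bridge.} We obtain another pair $(H',e')$ with the
same contraction. The two contributions cancel by (S1).

\emph{The new edge is a bridge, and two legs meet at one of its ends.} Exchange
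these legs and flip back. We obtain another pair $(H',e')$ with the same
integral over the contraction. The sign has changed three times, by (S1) and
(S2), so again the contributions cancel.

\emph{The new edge is a bridge between two blocks.} Every pair of blocks joined
by a bridge arises in this way exactly once. The contraction is the union of
the two blocks at a vertex, and its configuration space is the fiber product of
theirs over $E$. By (S1) and (S3), the contribution of $(H,e)$ is minus the
term in which the form $\gamma$ at the leg of one block is replaced by the
summand of $A$ belonging to the other block.

In $A'_\sigma[A]$ each pair of blocks occurs once, since the root singles out
one of them. In $\calS'[A]$ it occurs twice. Therefore
\[
\dd A_\sigma=A'_\sigma[\dd\gamma]-A'_\sigma[A],\qquad
\dd\calS=\langle\dd\gamma,A\rangle-\tfrac12\langle A,A\rangle .
\]
Together with
$\dd\langle\gamma,\dd\gamma\rangle=\langle\dd\gamma,\dd\gamma\rangle$, this
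gives both identities.
\end{proof}

\subsection{The action of a trivial bundle}
The forms $A_\sigma$ need not be exact, even if $B$ is a point. So we impose
the equation $F=0$ only after applying a difference operator in $m$. For $a<b$
let $(T_{ab}g)(m)=g(m+e_a-e_b)$, where $e_a$ is the standard basis of $\bbZ^n$,
and put
\[
P=\prod_{1\le a<b\le n}Q(T_{ab})^{3k},\qquad
P_{(S,j)}=\prod_{a<b\text{ in }S\cup\{j\}}Q(T_{ab})^{3k}.
\]
Every shift occurring in a subproduct of $P$ has supremum norm at most
$\rho=3kn^2\deg Q$. The operator $P_{(S,j)}$ is surjective on the functions
from $\bbZ^S$ to any real vector space, since it is the transpose of
multiplication by a nonzero Laurent polynomial.

Fix a vector $m^0$ with sum zero such that
\begin{equation}\label{eq-far}
\text{all partial sums of $m^0$ have absolute value greater than }3kR+n^2\rho .
\end{equation}
Let $D_s$ be the set of $m$ with sum zero and $|m-m^0|_\infty\le(n-s)\rho$. On
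$D_0$ all partial sums exceed $3kR$ in absolute value.

\begin{Def}
A potential is a \emph{solution below level $s$} if $P_\sigma F_\sigma=0$ on
$D_{|\sigma|}$ whenever $|\sigma|<s$. It is a \emph{solution} if this holds for
all $\sigma$.
\end{Def}

\begin{Prop}\label{prop-triv}
Let $E\to B$ be a trivial $M$-bundle over a closed oriented $k$-manifold, and
let $\eta$ be any propagator.
\begin{enumerate}
\item If $\gamma$ is a solution below level $s$ and $|\sigma|=s$, then
$(P_\sigma A_\sigma)(m)$ is exact for all $m\in D_s$.
\item If $\gamma$ is a solution, then $\int_B(PI)(m^0)=0$.
\end{enumerate}
\end{Prop}

\begin{proof}
We start with two observations.

First, consider a block with a leg $\sigma_1=(S_1,j_1)$. The shifts $T_{ab}$
with $a,b\in S_1\cup\{j_1\}$ change neither the class $\beta_m$ on the block
nor the forms at its other legs. So $P_{\sigma_1}$ acts only on the form at
this leg. If $\sigma_1$ occurs in $A_\sigma$, then $P_{\sigma_1}$ divides
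$P_\sigma$, and the shifts in the quotient map $D_{|\sigma|}$ into
$D_{|\sigma_1|}$. Hence, on any $M$-bundle, Theorem~\ref{thm-ME} gives
\begin{equation}\label{eq-closed}
\dd(P_\sigma A_\sigma)=0\text{ on }D_{|\sigma|}
\quad\text{if $\gamma$ is a solution below level $|\sigma|$.}
\end{equation}

Second, let $e$ be an edge of a block between the faces $a<b$. The shift
$T_{ab}$ does not change the forms at the legs, and it can be realized by
raising $n_e$ by one. So $Q(T_{ab})$ replaces $\eta$ by $Q(\tau^*)\eta$ on $e$.
A block has at most $3k$ edges, so $P$ contains a separate factor of this kind
for each of them. The same is true of $P_\sigma$ for the blocks in $A_\sigma$.
If $\eta=\eta^0$, the resulting integrand is supported where all
$|\delta\circ p_e|\le R$. This set is empty by \eqref{eq-delta}, because the
block has a simple cycle on which $|\beta_m|>3kR$. Thus
\begin{equation}\label{eq-zero}
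P_\sigma A_\sigma=0\ \text{ and }\ P\calS=0\ \text{ on }D_1,
\quad\text{for $\eta=\eta^0$ and any $\gamma$.}
\end{equation}

By Lemma~\ref{lem-prop}, there is a propagator for $E\times[0,1]$ that equals
$\eta$ at $1$ and the pull-back of $\eta^0$ at $0$. We claim that a solution
below level $s$ extends from $E\times\{1\}$ to $E\times[0,1]$. Proceed by
induction on $|\sigma|$, and first extend $\gamma_\sigma$ by pull-back. On
$D_{|\sigma|}$ the forms $P_\sigma F_\sigma$ are closed by \eqref{eq-closed},
and they vanish at $1$. Integration along $[0,1]$ gives primitives that vanish
at $1$. Since $P_\sigma$ is surjective, we can correct $\gamma_\sigma$ by forms
vanishing at $1$ so that $P_\sigma F_\sigma=0$ on $D_{|\sigma|}$.

For $|\sigma|=s$ and $m\in D_s$, the form $(P_\sigma A_\sigma)(m)$ is now
closed on $E\times[0,1]$, and it vanishes at $0$ by \eqref{eq-zero}. This
proves (1).

Let $\gamma$ be a solution, extended as above. The shifts in $P_\sigma$ do not
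affect $F_{\sigma^*}$ or $\gamma_{\sigma^*}$. Hence
$(P\langle F,F\rangle)(m^0)=0$, and by Theorem~\ref{thm-ME} we may compute
$\int_B(PI)(m^0)$ at $0$. There $P\calS$ vanishes at $m^0$. So does
$P\langle\gamma,\dd\gamma\rangle$, because
$P_\sigma\dd\gamma_\sigma=P_\sigma F_\sigma+P_\sigma A_\sigma=0$ on
$D_{|\sigma|}$. This proves (2).
\end{proof}

\section{The surgery families}\label{sec-fam}
\subsection{Surgery at a vertex}
Let $a=0$ (the \emph{black} case) or $a=1$ (the \emph{white} case). We regard
$S^a$ as an oriented manifold with a base point $*$; the two points of $S^0$
have opposite signs. Put
\[
W=(S^1\times D^3)\natural(S^{a+1}\times D^{3-a}).
\]
Let $T\cong[0,1]\times D^3$ be a tube around a short boundary-parallel arc, and
let $V\cong W\natural(S^2\times D^2)$ be the closure of $W\setminus T$. The
\emph{leaves} of $V$ are the cores $S^1$ and $S^{a+1}$ of $W$ and the meridian
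$S^2$ of $T$. They can be pushed into $\partial V$, a connected sum of three
copies of $S^1\times S^2$. There they are dual to the three \emph{belt
spheres}, which bound discs in $V$.

Choose a family $c\colon S^a\times[0,1]\to W$ of arcs, equal to the short arc
over $*$ and near the ends, that represents the Whitehead product of the two
cores in $\pi_{a+1}(W)$. For $a=0$ this is the commutator. For $a=1$ it is
$g\cdot z-z$, where $g\in\pi_1$ and $z\in\pi_2$ are the cores. Since $2+a<4$,
we may take all the arcs to be embedded. After traversing the family twice if
$a=1$, the normal framing of the short arc extends over the family, relative to
the ends. Removing the tubes from $S^a\times W$ leaves a bundle $\bV\to S^a$.
It is trivialized near its boundary $S^a\times\partial V$, and its fiber over
$*$ is $V$.

Call a form on $\bV$ \emph{admissible} if near the boundary it is pulled back
from a collar of $\partial V$. Admissible forms compute the cohomology of the
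space $Z$ obtained from $\bV$ by collapsing $S^a\times\partial V$ onto
$\partial V$, and similarly for products of such spaces. Integration over $\bV$
vanishes on differentials of admissible forms, so it defines a fundamental
class of $Z$.

\begin{Lem}\label{lem-vertex}
\begin{enumerate}
\item The leaves are a basis of the reduced homology of each fiber of $\bV$.
The dual basis is represented by closed admissible forms $\alpha_\ell$.
\item We have $H_1(Z)=H_1(V)$, and in the white case $H_2(Z)=H_2(V)$. The group
$H_3(Z)$ is generated by chains $\Sigma$ in $\bV$ with
$\partial\Sigma=S^a\times\Lambda$, where $\Lambda$ is a belt sphere of
dimension $2-a$.
\item Let $\ell,\ell'$ be the two cores and $\ell''$ the meridian. There is a
constant $\lambda\ne0$ such that
$\int_{\bV}\alpha_\ell\wedge\alpha_{\ell'}\wedge\nu=\lambda\int_{\ell''}\nu$
for every closed admissible $2$-form $\nu$.
\end{enumerate}
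\end{Lem}

\begin{proof}
For a fiber $V_s$, the homology $H_*(W,V_s)$ is one-dimensional and lies in
degree $3$. This gives the first claim of (1).

Let $\omega,\omega'$ be closed forms on $W$ dual to the cores and supported in
the two handles, so that $\omega\wedge\omega'=0$. A Whitehead product is
null-homologous. Hence on the family of tubes $\omega=\dd g$ and
$\omega'=\dd g'$, where $g$ and $g'$ vanish near the ends. Extend $g$ and $g'$
to $S^a\times W$ by a cut-off. Then $\alpha_\ell=\omega-\dd g$ and
$\alpha_{\ell'}=\omega'-\dd g'$ are admissible, and
\[
\alpha_\ell\wedge\alpha_{\ell'}=\dd(\omega\wedge g'-g\,\alpha_{\ell'}).
\]
On the tubes, $\alpha_{\ell'}$ vanishes and $\omega\wedge g'$ is closed. So
Stokes' theorem gives (3), with
$\lambda=\pm\int_{S^a\times[0,1]}g\;c^*\omega'$. This integral counts the
intersections of $c$ with the cocore of the second handle, each weighted by the
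number of preceding turns around the first handle. It equals $\pm1$ for the
Whitehead product and $\pm2$ for its double.

To finish (1), take a class $\nu\in H^2(\bV)$ that is dual to $\ell''$ on each
fiber. It exists because the homology of the fibers is carried by the boundary,
so that the monodromy is trivial. We must arrange that its restriction to
$S^a\times\partial V$ is pulled back from $\partial V$. If $a=0$, the products
$\nu\alpha_\ell$ and $\nu\alpha_{\ell'}$ integrate to zero over the boundary of
each fiber. So $\nu$ vanishes on both belt $2$-spheres, and its two
restrictions agree. If $a=1$, the restriction has the form
$\nu_0+\dd s\wedge\vartheta$ with $\vartheta\in H^1(\partial V)$. Subtracting a
multiple of $\dd s\wedge\alpha_\ell$, we make $\vartheta$ vanish on $\ell$. The
products $\nu^2$ and $\nu\alpha_{\ell'}$ integrate to zero over $\partial\bV$,
so $\vartheta$ vanishes on both belt circles. Thus $\vartheta=0$.

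By (1), $H_*(V)$ injects into $H_*(Z)$. For $s\ne*$ we have
$H_q(Z,V)\cong H_{q-a}(V_s,\partial V_s)$. This group vanishes for $q<2+a$, and
for $q=3$ it is isomorphic to the span of the belt spheres $\Lambda$ of
dimension $2-a$. By (1) and the Leray--Hirsch theorem, all cohomology classes
of $\bV$ vanish on $S^a\times\Lambda$. So this cycle bounds, and (2) follows.
\end{proof}

\subsection{The necklace}
Let $\Gamma$ be the graph with vertex set $\bbZ/2k$ that has one edge from
$i-1$ to $i$ for odd $i$ and two such edges for even $i$. It is trivalent and
has no bridges. We color the odd vertices black and the even ones white. We
draw $\Gamma$ on the sphere and give the numbers $1,\dots,k$ to the faces
bounded by the double edges. Put
\[
\mu=\bigl(1,2,\dots,n-1,-\tfrac12n(n-1)\bigr),\qquad
\beta=\beta_\mu\in H^1(\Gamma;\bbZ).
\]
All partial sums of $\mu$ are nonzero.

\begin{Lem}\label{lem-unique}
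Let $r\ge1$. Suppose that $G$ is a planar graph and that $G\to\Gamma$ is an
isomorphism of abstract graphs under which $\beta_m$ corresponds to $r\beta$.
Then the entries of $m$ have greatest common divisor $r$. For $m=r\mu$ there is
exactly one such pair.
\end{Lem}

\begin{proof}
The first claim holds because the face boundaries generate $H_1(G;\bbZ)$. In
any spherical embedding of $\Gamma$, the $i$-th double edge bounds a face. The
orientation of its boundary determines the cyclic orders at its two vertices,
and $\beta$ takes the value $\pm i$ on it. Since $-i$ is not an entry of $\mu$,
the embedding is the given one. The entries of $\mu$ are distinct, so the
numbering of the faces is determined as well.
\end{proof}

Embed $\Gamma$ in the interior of $K$ so that the generator of $H^1(K;\bbZ)$
restricts to $\beta$. In a small ball at the middle of each edge from $i-1$ to
$i$, replace the edge by a Hopf link $S^1\sqcup S^2$. The circle is attached to
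the half-edge at $i-1$, and the sphere to the half-edge at $i$. We call these
two components \emph{partners}.

Thicken the three half-edges at $i$ together with the spheres attached to them.
The result is a copy $V_i$ of the black or white model $V$, with these spheres
as leaves. The $V_i$ are disjoint. Choose one $2$-dimensional leaf of $V_i$ as
the meridian, and add to $V_i$ a thickening $T_i$ of the small $3$-ball that it
bounds. This gives a copy $W_i$ of $W$, which meets no $V_j$ other than $V_i$
and $V_{i-1}$.

Let $B_i=S^0$ for black $i$ and $B_i=S^1$ for white $i$. Then $B=\prod_iB_i$ is
a closed oriented $k$-manifold, consisting of $2^k$ tori. For
$s=(s_i)\in B$, replace each $V_i$ by the fiber of $\bV_i$ over $s_i$. We
obtain a bundle over $B$, trivialized near its fiberwise boundary
$B\times\partial K$.

\begin{Lem}\label{lem-sphere}
This is a bundle with fiber $K$ and group $\Diff_\partial(K)$. It is trivial
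over every component of $B$ on which some black coordinate equals $*$. Over the
remaining torus it is pulled back, by the collapse map to $S^k$, from a class
$x\in\pi_k\BDiff_\partial(K)$.
\end{Lem}

\begin{proof}
Over $\{s_{i-1}=*\}$ the tube $T_i$ is left intact. By construction,
$\bV_i\cup(B_i\times T_i)$ is isomorphic to $B_i\times W_i$ relative to the
boundary. So the bundle over $\{s_{i-1}=*\}$ is pulled back from
$\{s_{i-1}=s_i=*\}$. Continuing around the necklace, we find that it is
trivial. Every component of $B$ meets such a set, and the first two claims
follow.

Juxtaposition makes $\BDiff_\partial(K)$ a connected topological monoid up to
equivalence, hence a loop space. The classifying map of the last torus is
null-homotopic on each coordinate subtorus of codimension one. The suspension
of the union of these subtori is a wedge of spheres, each of which factors
through the suspension of one subtorus. So the map is null-homotopic on the
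union, and it factors through the quotient $S^k$.
\end{proof}

\subsection{Families with fiber $M$}\label{ssec-E}
Fix an orientation-preserving embedding $K\subset M$ on whose core $\xi$ has
value $1$. For each $r\ge1$, fix an orientation-preserving embedding
$\iota_r\colon K\to\operatorname{int}K$ that multiplies $H_1$ by $r$. Let
$x_r\in\pi_k\BDiff(M)$ be the image of $x$ under $\iota_r$. These elements
commute also when $k=1$, since they come from the abelian group
$\pi_1\BDiff_\partial(K)$.

Consider a finite sum $\sum N_rx_r$ with integer coefficients. For each $r$,
take $|N_r|$ embeddings isotopic to $\iota_r$, all the images being disjoint.
Perform the surgery above in all of these solid tori, with the same parameter
$s\in B$. In those with $N_r<0$, we first reflect one fixed white coordinate.
The result is an $M$-bundle $E\to B$. By Lemma~\ref{lem-sphere},
\begin{equation}\label{eq-trivial}
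E\text{ is trivial if }\sum N_rx_r=0 .
\end{equation}

From now on $V_i\subset M$, $\bV_i$ and $Z_i$ denote the disjoint unions over
all the solid tori. Each component of $V_i$ lifts to $\tilde M$. The cyclic
cover of a fiber of $E$ is obtained by performing the surgery on all the lifts.

\section{Evaluation of the action}\label{sec-eval}
Throughout this section, $E\to B$ is the bundle of subsection~\ref{ssec-E}.

\subsection{Local forms}
For a set $U$ of vertices of $\Gamma$, write $B_U=\prod_{i\in U}B_i$. A form on
$E$ is \emph{$U$-local} if, for every $i\notin U$, it is independent of $s_i$
on a neighborhood of $M\setminus\operatorname{int}V_i$. Here ``independent''
means pulled back along the projection that forgets $s_i$. Let $\calF_d$ be the
span of the $U$-local forms with $|U|\le d$. A form on $C_2(E)$ is \emph{local}
if, for every $i$, it is independent of $s_i$ where both points lie over such a
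neighborhood.

We need a way of extending forms from $V$ to $\bV$. By Hodge theory and
Lemma~\ref{lem-vertex}(1), there are a continuous operator $h$ on $\Omega^*(V)$
and continuous functionals $c_\ell$, vanishing on exact forms, with
\[
\omega=\sum c_\ell(\omega)\,\alpha_\ell|_V+\dd h\omega+h\dd\omega .
\]
Here the constant function is included among the $\alpha_\ell$. Using cut-offs,
choose a continuous linear map $e\colon\Omega^*(V)\to\Omega^*(\bV)$ such that
$e\omega$ equals $\omega$ over $*$ and on a fixed collar of the boundary. Then
\[
\mathsf R\omega=\sum c_\ell(\omega)\,\alpha_\ell+\dd eh\omega+eh\dd\omega
\]
is a chain map with the same two properties. Being continuous, it also acts on
forms that depend on further variables. We extend it by the identity outside
$V_i$ and denote it by $\mathsf R_i$. After this we enlarge each $V_i$ by an
outer collar, without changing the notation.

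Let $\pi_i$ be the restriction to $\{s_i=*\}$ followed by $\mathsf R_i$. Away
from $V_i$, it simply sets $s_i=*$. The $\pi_i$ are commuting idempotent chain
maps of $\Omega^*(E)$. Hence there is a direct sum of complexes
\begin{equation}\label{eq-split}
\Omega^*(E)=\bigoplus_U\Omega_U,\qquad
\omega_U=\prod_{i\in U}(1-\pi_i)\prod_{i\notin U}\pi_i\,\omega ,
\end{equation}
and the elements of $\Omega_U$ are $U$-local.

\subsection{A local propagator}
\begin{Lem}\label{lem-local}
The bundle $E$ has a local propagator.
\end{Lem}

\begin{proof}
Let $\mathsf R_j$ act in the second variable $y$, on all lifts of $V_j$. This
is defined wherever the first variable $x$ stays away from the original,
unenlarged $V_j$. It preserves one-sidedness and the integrals over the
spheres.

Let $\eta^i$ be a propagator for the family over $B_i$ in which only $s_i$
varies. For $x$ in the outer half of the collar added to $V_i$,
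Lemma~\ref{lem-prop} gives $\eta^i-\mathsf R_i\eta^0=\dd\kappa_i$ with
$\kappa_i$ one-sided. Let $\chi_i(x)$ be supported in this half and equal to
$1$ near $\partial V_i$. Put
\[
\eta=\Bigl(\prod_{j\ne i}\mathsf R_j\Bigr)\bigl(\eta^i-\dd(\chi_i\kappa_i)\bigr)
\ \text{ for $x$ over $V_i$},\qquad
\eta=\Bigl(\prod_j\mathsf R_j\Bigr)\eta^0\ \text{ for all other $x$}.
\]
These formulas agree near $\partial V_i$ and define a local propagator.
\end{proof}

We fix such a propagator $\eta$. Let $i\ne j$, and choose components of $V_i$
and $V_j$ together with lifts to $\tilde M$. By locality, $\eta$ defines a
class in $H^3(Z\times Z')$, where $Z$ and $Z'$ are the corresponding components
of $Z_i$ and $Z_j$.

\begin{Lem}\label{lem-edge}
This class is a sum of products $\alpha_\ell\times\nu_\ell$. Here $\ell$ runs
over the $1$-dimensional leaves of either factor whose partner belongs to the
other one of the two vertices $i,j$, and $\nu_\ell$ is a class of degree $2$ on
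the other factor. The value of $\nu_\ell$ on a $2$-dimensional leaf is $\pm1$
if the lifts of the two leaves form a lifted Hopf link, and is $0$ otherwise.
\end{Lem}

\begin{proof}
Let $z$ be a cycle in $Z$. Integrating $\eta$ over $z$, with all parameters
other than $s_i$ at the base point, gives a closed form on the complement in
$\tilde M$ of the lifts of $\operatorname{int}V_i$. This complement is
connected.

If $\dim z=3$, the form is a constant function. It vanishes near one end of
$\tilde M$ by one-sidedness, so
\begin{equation}\label{eq-point}
\int_{z\times\{p\}}\eta=0,\qquad\text{and likewise}\qquad
\int_{\{p\}\times z}\eta=0 .
\end{equation}

Let $\dim z=2$. The group $H_1(Z')$ has the $1$-dimensional leaves $\ell$ as a
basis. Unless the partner of $\ell$ belongs to $i$, the small disc spanning
$\ell$ misses $V_i$, and then $\int_{z\times\ell}\eta=0$. If $z$ is a leaf,
Stokes' theorem shows that this integral is, up to sign, the intersection
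number of $z$ with the lifted disc. The same arguments apply with the two
factors exchanged.
\end{proof}

\begin{Cor}\label{cor-embed}
Let $H$ be a graph without loops. Place its vertices in lifted components of
pairwise distinct $Z_i$. If the product of the classes of $\eta$ over the edges
of $H$ is nonzero, then this assignment of vertices extends to an embedding of
$H$ in $\Gamma$.
\end{Cor}

\begin{proof}
Expand the product by Lemma~\ref{lem-edge}. Each term assigns to every edge of
$H$ a leaf $\ell$, and hence an edge of $\Gamma$ with the right endpoints.
Since $\alpha_\ell^2=0$, the assignment is injective in every nonzero term.
\end{proof}

Loops need a separate argument.

\begin{Lem}\label{lem-loop}
For $q\ne0$, the form $\eta(x,\tau^qx)$ represents zero in $H^3(Z_i)$.
\end{Lem}

\begin{proof}
Work with one component $\bV\to S^a$ and one lift of it. Let $\psi$ be the
pull-back of $\eta$ to $\bV\times_{S^a}\bV$ by $(x,y)\mapsto(x,\tau^qy)$. Over
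$*$ the class of $\psi$ is given by linking numbers of leaves. These vanish,
because partners belong to different vertices. By locality, $\psi$ is then
exact on $S^a\times\partial V\times\partial V$. Restriction to this subspace is
injective in cohomology, by Lemma~\ref{lem-vertex}(1) and Leray--Hirsch. So
$\psi$ is exact.

Take $\Sigma$ and $\Lambda$ as in Lemma~\ref{lem-vertex}(2), and a point
$p\in\Lambda$. Since $\Lambda$ is a sphere, its diagonal differs from
$\Lambda\times p+p\times\Lambda$ by the boundary of a chain $D$ in
$\Lambda\times\Lambda$. Therefore
\[
\operatorname{diag}(\Sigma)-\Sigma\times p-p\times\Sigma\pm S^a\times D
\]
is a cycle, and $\psi$ integrates to zero over it. The last term contributes
nothing by locality, and the two middle terms contribute nothing by
\eqref{eq-point}. Hence $\int_\Sigma\eta(x,\tau^qx)=0$.
\end{proof}

\subsection{A local solution}
\begin{Prop}\label{prop-sol}
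Suppose that $E$ is trivial and that $m^0$ satisfies \eqref{eq-far}. Then there
is a solution for $\eta$ with $\gamma_\sigma(m)\in\calF_{2|\sigma|-2}$ for all
$\sigma$ and $m$.
\end{Prop}

\begin{proof}
Assume that the forms below level $|\sigma|$ have been found, and put
$d=2|\sigma|-2$. Consider a term of $A_\sigma$ whose block has $v$ vertices and
carries the forms $\gamma_{\sigma_1},\dots,\gamma_{\sigma_l}$. Counting the
vertices of the branch gives $v+\sum(2|\sigma_j|-1)=d+1$. Split the integral
with a partition of unity, so that each vertex other than the root meets at
most one $V_i$. This shows that the term lies in $\calF_{d'}$, where
\begin{equation}\label{eq-count}
d'=v-1+\sum(2|\sigma_j|-2)=d-l .
\end{equation}
For $m\in D_{|\sigma|}$, the form $\omega=(P_\sigma A_\sigma)(m)$ therefore lies
in $\calF_d$. It is exact by Proposition~\ref{prop-triv}(1). Since $P_\sigma$
is surjective, it suffices to find a primitive of $\omega$ in $\calF_d$.

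Each component $\omega_U$ in \eqref{eq-split} is exact in $\Omega_U$. If
$|U|\le d$, it thus has a primitive in $\calF_d$. If $|U|\ge d+2$, it vanishes.
If $|U|=d+1$, it is a sum over $i\in U$ of closed forms $\omega_{U,i}$ on
$B_{U\setminus i}\times\bV_i$ that vanish near the boundary. A primitive of
$\omega_{U,i}$ vanishing near the boundary would be $(U\setminus i)$-local, so
it remains to find one.

The form $\omega_{U,i}$ vanishes on $\{s_j=*\}$ for each $j\in U\setminus i$.
By the K\"unneth formula, its class relative to the boundary is determined by
that of
\[
\int_{B_{U\setminus i}}\omega_{U,i}=(1-\pi_i)\bar\omega,\qquad
\bar\omega=\int_{B_{U\setminus i}}\omega\ \in\Omega^*(\bV_i),
\]
where the parameters outside $U$ are at the base point. The form $\bar\omega$
is admissible, and $1-\pi_i$ maps admissible forms to forms that vanish near
the boundary. So it is enough to show that $[\bar\omega]=0$ in $H^*(Z_i)$.

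For $|\sigma|=1$ this is Lemma~\ref{lem-loop}. Let $|\sigma|\ge2$. Integration
over $B_j$ annihilates forms that are independent of $s_j$. By
\eqref{eq-count}, the only contributions to $\bar\omega$ come from blocks with
$l=0$, and from configurations with exactly one vertex over each $V_j$,
$j\in U$. Such a block has no loops. Its root meets two edges, and its other
vertices meet three. If it embedded in $\Gamma$, the third edge at the root
would be a bridge of $\Gamma$. So $[\bar\omega]=0$ by
Corollary~\ref{cor-embed}.
\end{proof}

\subsection{The main theorem}
\begin{Thm}\label{thm-main}
Let $M$ satisfy Assumptions~\ref{ass1} and \ref{ass2}. Let $k\ge1$, and let $L$
be an integer with $L>3kR+n^2\rho$. Then $x_L,x_{2L},x_{3L},\dots$ are a basis
of a free abelian subgroup of $\pi_k\BDiff(M)=\pi_{k-1}\Diff(M)$.
\end{Thm}

\begin{proof}
Suppose that $\sum N_rx_r=0$, where $r$ runs over positive multiples of $L$,
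and fix an $r$ with $N_r\ne0$. The vector $m^0=r\mu$ satisfies \eqref{eq-far},
and the bundle $E$ is trivial by \eqref{eq-trivial}. Take $\eta$ and $\gamma$
from Lemma~\ref{lem-local} and Proposition~\ref{prop-sol}. By
Proposition~\ref{prop-triv}(2),
\begin{equation}\label{eq-contr}
\int_B(PI)(m^0)=0 .
\end{equation}

We now compute $\int_BI(m)$ directly, for $|m-m^0|_\infty\le\rho$. A form on
$B$ that is independent of one of the $2k$ parameters has integral zero.
Counting as in \eqref{eq-count}, a block with $l$ legs contributes to $\calS$ a
sum of forms depending on at most $2k-l$ parameters. For
$\langle\gamma,\dd\gamma\rangle$ the bound is
$1+(2|\sigma|-2)+(2|\sigma^*|-2)=2k-1$. So only planar graphs $G$ without
bridges contribute, and only through configurations with one vertex over each
$V_i$.

The contribution of these configurations is a finite sum of integrals of
products of the classes of Lemma~\ref{lem-edge} over products of components of
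the $Z_i$. As in Corollary~\ref{cor-embed}, a nonzero term of the expansion
determines an isomorphism $G\to\Gamma$. It contains the class $\alpha_\ell$ of
each $1$-dimensional leaf of the chosen components exactly once.

In such a term, each class $\nu_\ell$ enters only through its values on leaves.
This follows from Lemma~\ref{lem-vertex}(3) at a black vertex and from
Lemma~\ref{lem-vertex}(2) at a white one. By Lemma~\ref{lem-edge}, every edge
of $G$ must therefore correspond to a lifted Hopf link. This means that all the
components lie in a single solid torus, say of winding number $r'$, and that
$\beta_m$ corresponds to $r'\beta$. Conversely, when these two conditions hold,
there is exactly one such choice of lifts modulo $\tau$. The term is then, up
to sign, the product of the $2k$ nonzero constants $\lambda$ of
Lemma~\ref{lem-vertex}(3).

By Lemma~\ref{lem-unique}, the entries of such an $m$ have greatest common
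divisor $r'$. So $m-m^0$ is divisible by $L$. Since $L>\rho$, we get $m=m^0$
and $r'=r$. By the same Lemma, each of the $|N_r|$ solid tori of winding number
$r$ contributes exactly one term. These terms are equal, since they depend only
on the constants $\lambda$ and on linking numbers, and the embeddings are
isotopic. Thus $\int_BI(m)$ is nonzero for $m=m^0$ and zero for the other $m$
under consideration.

The vectors $e_a-e_b$ with $a<b$ generate a pointed cone. So the coefficient of
the zero shift in $P$ is a power of $Q(0)$, which is nonzero. This contradicts
\eqref{eq-contr}.
\end{proof}

\section{Generalizations}\label{sec-gen}
\subsection{Manifolds with boundary}
The classes $x_r$ are supported in a solid torus, which allows us to drop the
requirement that the manifold be closed.

\begin{Thm}\label{thm-bdry}
Let $X$ be a compact oriented smooth $4$-manifold that has a connected infinite
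cyclic cover with finite Betti numbers. Then $\pi_j\Diff_\partial(X)$ contains
a free abelian group of infinite rank for every $j\ge0$.
\end{Thm}

\begin{proof}
If $X$ is closed, this is Theorem~\ref{thm-main}. Otherwise let $M$ be the
double of $X$, with the cover pulled back by the folding map. We have
$H_*(X;\bbQ(t))=0$. Duality gives $H_*(X,\partial X;\bbQ(t))=0$, and hence
$H_*(\partial X;\bbQ(t))=0$. By the Mayer--Vietoris sequence, $M$ satisfies
Assumption~\ref{ass2}. Choose $K$ in the interior of $X$. The classes $x_{L},
x_{2L},\dots$ then come from commuting elements of
$\pi_{j+1}\BDiff_\partial(X)$, which are independent because their images are.
\end{proof}

In particular, the conclusion holds for every compact oriented $4$-manifold
that fibers over the circle with connected fiber.

\subsection{Spaces of $2$-knots}
\begin{Cor}
For every smooth embedding $f\colon S^2\to S^4$ and every $k\ge2$, the group
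$\pi_k(\Emb(S^2,S^4),f)$ has infinite rank.
\end{Cor}

\begin{proof}
The exterior $X$ of $f$ has the homology of a circle. So its infinite cyclic
cover has finite Betti numbers \cite{Mi}. Consider the independent classes in
$\pi_k\BDiff_\partial(X)$ from the proof of Theorem~\ref{thm-bdry}. Each is the
image of the same class $x$ under an embedding of $K$. There are at most two
isotopy classes of orientation-preserving embeddings $K\to S^4$, so these
classes have at most two distinct images in $\pi_k\BDiff(S^4)$. Their
differences show that the kernel of the second map in the exact sequence
\[
\pi_k\Emb(S^2\times D^2,S^4)\to\pi_k\BDiff_\partial(X)\to\pi_k\BDiff(S^4)
\]
has infinite rank. Hence so does the first group. Finally, the fiber of the
restriction $\Emb(S^2\times D^2,S^4)\to\Emb(S^2,S^4)$ is equivalent to the
space of maps $S^2\to O(2)$, and hence to $O(2)$. So the restriction is
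injective on $\pi_k$ for $k\ge2$.
\end{proof}

\appendix
\section{Signs of planar graphs}\label{app-sign}
We use the standard comparison of orientations of a graph; see \cite{CV}. Let
$G$ be a planar graph with ordered edges. Choose auxiliary directions of the
edges and an order of the vertices.

The half-edges can be listed edge by edge, with the tail before the head. They
can also be listed vertex by vertex, following the cyclic orders. Let $\eps_1$
be the sign of the permutation relating the two lists. Next consider the exact
sequence
\[
0\to H_1(G)\to C_1(G)\to C_0(G)\to\bbR\to0 .
\]
The middle terms are oriented by our choices, and $H_1(G)$ is oriented by the
boundaries of the faces $1,\dots,n-1$. Let $\eps_2$ be the sign of the
determinant of this sequence.

We put $\eps=\eps_1\eps_2$. Reversing an edge or exchanging two vertices
changes both factors, while exchanging two edges changes only $\eps_2$. So
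$\eps$ depends only on the order of the edges, and is alternating in it.

For (S1), let $h_1,\dots,h_4$ be the half-edges at the $4$-valent vertex, in
cyclic order, and let $u,v$ be the tail and head of the new edge. The two
expansions have the vertices $(h_1,h_2,u)$, $(v,h_3,h_4)$ and $(h_2,h_3,u)$,
$(v,h_4,h_1)$. These lists differ by a $4$-cycle, so the signs $\eps_1$ are
opposite. The signs $\eps_2$ agree, since both can be computed in the same way
on the contracted graph.

For (S2), the operation does not change the chain complex or the homology
classes of the face boundaries. It changes $\eps_1$ by a transposition.

For (S3), direct the bridge from $t$ to $t'$ and list the vertices of $t$
first. Use the faces in $S$, followed by those in $S^*$, as a basis of
$H_1(G)=H_1(t)\oplus H_1(t')$. Then each of $\eps_1$ and $\eps_2$ is the
product of a sign depending only on $t$ and a sign depending only on $t'$, up
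to the signs of the change of basis and of some shuffles. These last signs
depend only on $\sigma$. This defines $\eps$ on branches, up to one overall
sign for each type, and proves (S3). Properties (S1) and (S2) for a branch
follow by completing it to a planar graph.

\begin{thebibliography}{99}
\bibitem{AR} D.~Auckly and D.~Ruberman, \emph{Families of diffeomorphisms,
embeddings, and positive scalar curvature metrics via Seiberg--Witten theory},
preprint (2025).
\bibitem{AS} S.~Axelrod and I.~M.~Singer, \emph{Chern--Simons perturbation
theory II}, J.\ Diff.\ Geom.\ \textbf{39} (1994), 173--213.
\bibitem{BN} D.~Bar-Natan, \emph{On the Vassiliev knot invariants}, Topology
\textbf{34} (1995), 423--472.
\bibitem{BC} R.~Bott and A.~S.~Cattaneo, \emph{Integral invariants of
$3$-manifolds II}, J.\ Diff.\ Geom.\ \textbf{53} (1999), 1--13.
\bibitem{BG} R.~Budney and D.~Gabai, \emph{Knotted $3$-balls in $S^4$},
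arXiv:1912.09029.
\bibitem{BG2} R.~Budney and D.~Gabai, \emph{On the automorphism groups of
hyperbolic manifolds}, arXiv:2303.05010.
\bibitem{CM} A.~S.~Cattaneo and P.~Mn\"ev, \emph{Remarks on Chern--Simons
invariants}, Commun.\ Math.\ Phys.\ \textbf{293} (2010), 803--836.
\bibitem{CR} A.~S.~Cattaneo and C.~A.~Rossi, \emph{Higher-dimensional $BF$
theories in the Batalin--Vilkovisky formalism: The BV action and generalized
Wilson loops}, Commun.\ Math.\ Phys.\ \textbf{221} (2001), 591--657.
\bibitem{CV} J.~Conant and K.~Vogtmann, \emph{On a theorem of Kontsevich},
Algebr.\ Geom.\ Topol.\ \textbf{3} (2003), 1167--1224.
\bibitem{K} M.~Kontsevich, \emph{Feynman diagrams and low-dimensional
topology}, First European Congress of Mathematics, Vol.~II, Birkh\"auser
(1994), 97--121.
\bibitem{KT} G.~Kuperberg and D.~P.~Thurston, \emph{Perturbative $3$-manifold
invariants by cut-and-paste topology}, arXiv:math/9912167.
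\bibitem{L} C.~Lescop, \emph{On the cube of the equivariant linking pairing for
knots and $3$-manifolds of rank one}, arXiv:1008.5026.
\bibitem{LXZ} J.~Lin, Y.~Xie and B.~Zhang, \emph{On the mapping class groups of
$4$-manifolds with $1$-handles}, preprint (2025).
\bibitem{Mi} J.~Milnor, \emph{Infinite cyclic coverings}, Conference on the
Topology of Manifolds, Prindle, Weber \& Schmidt (1968), 115--133.
\bibitem{W1} T.~Watanabe, \emph{Some exotic nontrivial elements of the rational
homotopy groups of $\mathrm{Diff}(S^4)$}, arXiv:1812.02448.
\bibitem{W2} T.~Watanabe, \emph{Addendum to: Some exotic nontrivial elements of
the rational homotopy groups of $\mathrm{Diff}(S^4)$ (homological
interpretation)}, arXiv:2109.01609.
\bibitem{W3} T.~Watanabe, \emph{Theta-graph and diffeomorphisms of some
$4$-manifolds}, arXiv:2005.09545.
\end{thebibliography}

\end{document}
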